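# The Equivariant Tamagawa Number Conjecture at the prime 2 for ordinary modular forms, with coefficients in the Hecke algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cyclotomic main conjecture at $p=2$, with coefficients in the Hecke algebra, for ordinary newforms of weight two whose residual representation is non-solvable, semistable and generic in an explicit sense. The Birch and Swinnerton-Dyer formula at the corresponding primes above 2 follows for modular abelian varieties of analytic rank zero, with no restriction on the dimension. No Eisenstein congruence is used. Their place is taken by a parity argument: modulo 2, the diagonal of a Hecke operator counts involutions, so a quaternionic eigenform without congruences is a combination of CM divisors.

## 1 Introduction

### 1.1 Motivation

**Equivariant conjectures over Hecke algebras.** Fouquet [Fo] formulates the Equivariant Tamagawa Number Conjecture (ETNC) with coefficients in a local Hecke algebra. At an ordinary prime $p$, its formulation with $p$-adic $L$-functions says that one such function, defined over the Hecke algebra, generates the determinant of a Selmer complex. One divisibility comes from Kato's Euler system [Ka]. In [Fo] the other comes from the Eisenstein congruences of Skinner and Urban [SU]. Later work has weakened the hypotheses and reached non-ordinary forms [FW, CLW, Xu]. These papers all assume that $p$ is odd, and all rely on congruences on unitary groups in four variables.

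**The prime 2.** At $p=2$ there are recent converse theorems for elliptic curves [OAI, BT], and these are the closest results known to us. The residual image of an elliptic curve at 2 is solvable. For a general newform it is $\mathrm{SL}_2(\mathbb F_{2^d})$, and for $d\ge2$ we know of no previous case of the main conjecture. We treat this situation by a method which stays on $\mathrm{GL}_2$ and its inner forms.

### 1.2 Main results

Let $f$ be a newform of weight 2, trivial character and odd level. Let $\bar\rho$ be its residual representation at a prime above 2, and $N$ the conductor of $\bar\rho$.

**Assumption 1.1.**

1. The image of $\bar\rho$ is $\mathrm{SL}_2(\mathbb F)$ for a finite field $\mathbb F$, and the reduction $\alpha$ of $a_2(f)$ lies in $\mathbb F\setminus\{0,1\}$.
2. Complex conjugation $c$ satisfies $\bar\rho(c)\neq1$.
3. $N$ is squarefree. Thus $\bar\rho|_{G_{\mathbb Q_\ell}}\simeq\left(\begin{smallmatrix}1&b_\ell\\0&1\end{smallmatrix}\right)$ for $\ell\mid N$, with $b_\ell$ ramified.
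4. No non-zero homomorphism $\xi:G_{\mathbb Q}\to\mathbb F$ unramified outside $N\infty$ satisfies $\xi|_{G_{\mathbb Q_\ell}}\in\mathbb Fb_\ell$ for all $\ell\mid N$.

This assumption is in force throughout. Let $\mathcal N$ be the set of newforms $h$ of weight 2, trivial character and odd level, with residual representation $\bar\rho$ and $a_2(h)\equiv\alpha$. Their levels need not be squarefree.

Let $\Sigma$ be a finite set of primes containing 2 and the primes dividing the level of $f$. Let $\mathbf T_\Sigma$ be the Hecke algebra of the forms of $\mathcal N$ unramified outside $\Sigma$. Let $\mathcal G_\Sigma$ be the Galois group of the maximal real abelian pro-2 extension of $\mathbb Q$ unramified outside $\Sigma$. Section 3 defines two elements of $\mathbf T_\Sigma[[\mathcal G_\Sigma]]$: the 2-adic $L$-function $\mathcal L_\Sigma$ and the determinant $\mathcal D_\Sigma$ of the Selmer complex.

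**Theorem 1.2.** *The elements $\mathcal L_\Sigma$ and $\mathcal D_\Sigma$ generate the same ideal of $\mathbf T_\Sigma[[\mathcal G_\Sigma]]$. This ideal is the Fitting ideal of the dual $\Sigma$-imprimitive Selmer group.*

**Corollary 1.3.** *For every $h\in\mathcal N$ and every Dirichlet character $\chi$ of 2-power order, the main conjecture for $h\otimes\chi$ over the $\mathbb Z_2$-extension of $\mathbb Q$ holds integrally. That is, $(\mathcal L_\Sigma(h,\chi))=(\mathcal D_\Sigma(h,\chi))$ whenever $h$ and $\chi$ are unramified outside $\Sigma$. Both sides have $\mu$-invariant zero.*

**Corollary 1.4.** *Let $h\in\mathcal N$ and $\chi^2=1$. Then $L(h\otimes\chi,1)\neq0$ if and only if $\mathrm{Sel}(h,\chi)$ is finite. In that case*
$$\operatorname{length}\mathcal O/L^{\rm alg}(h,\chi)=\operatorname{length}\mathrm{Sel}(h,\chi)+\sum_{\ell\ne2}\mathrm{tam}_\ell(h,\chi).$$

The notation is explained in sections 2 and 3. For $\chi=1$ this is the Birch and Swinnerton-Dyer formula for the abelian variety of $h$ at the chosen prime above 2, written with the canonical period.

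**Example.** The curve $X_0^+(67)$ is $y^2=x^6+2x^5+x^4-2x^3+2x^2-4x+1$. Its newform has $a_2^2+3a_2+1=0$, so $\alpha$ has order 3. The sextic has exactly one root modulo 3, which gives an element of order 5. Hence the image is $\mathrm{SL}_2(\mathbb F_4)$. The sextic is not totally real. Modulo 67 it is $(x^2-11x-9)^2(x^2+24x+24)$, with irreducible last factor, so its splitting field over $\mathbb Q_{67}$ is not $\mathbb Q_{67}(\sqrt{-67})$. Thus Assumption 1.1 holds.

### 1.3 Outline of the proofs

**Reduction to one form.** We first show that both $\mu$-invariants vanish. On the analytic side, modular symbols with 2-power denominators generate enough homology; this approach to $\mu$-invariants is that of Kim and Sun [KS]. On the algebraic side, a positive $\mu$-invariant would produce twists with too large a $\lambda$-invariant for Kato's theorem. As in [GV, EPW, Fo], it then suffices to prove the missing inequality at one point.

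**A form without congruences.** We raise the level until the deformation problem with prescribed Atkin–Lehner signs is rigid. This follows Ramakrishna and Khare [Ra, Kh]. Level raising is used to shrink Selmer groups in [BD, Zh], and at 2 in [LL]. We use that $\mathfrak{sl}_2$ modulo scalars is the Frobenius twist of $\bar\rho$, a fact exploited by Dummigan [Du].

**Involutions.** Let $\phi$ be the resulting eigenform on a definite quaternion algebra. The projector onto $\phi$ is an integral Hecke operator with diagonal $\phi^2$, up to a unit. Modulo 2 this diagonal counts involutions, hence CM points, and $\phi^2$ is a Galois conjugate of $\phi$. So some toric period of $\phi$ is as indivisible by 2 as the symmetries allow. This is the main new step. Kazalicki and Kohen [KK] earlier used CM points to study the parity of the modular degree at prime conductor.

Gross's formula turns the period into an upper bound for the valuation of two special values. A matching lower bound for the Selmer groups comes from Tamagawa factors and from the non-zero class of $H^1(\mathrm{SL}_2(\mathbb F),\mathbb F^2)$.

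**Discussion of the hypotheses.** We do not prove the conjecture at 2 in full. Non-ordinary forms and higher weights are not treated, and each part of Assumption 1.1 is used. Part 2 removes the cohomology of the real place. Part 4 is the non-vanishing of one determinant over $\mathbb F$; it excludes infinitesimal twists, which our level raising cannot remove. Nothing is assumed about the size of any Selmer group.

## 2 Notations

**General notations.** Fix embeddings of $\bar{\mathbb Q}$ in $\mathbb C$ and $\bar{\mathbb Q}_2$, and normalize the valuation by $v(2)=1$. Put $W=W(\mathbb F)$. Let $\mathcal O$ be the ring of integers of a finite extension of $W[1/2]$, large enough for the context, with uniformizer $\varpi$. The sign $\sim$ means equality up to a unit.

Frobenius elements are arithmetic, $\varepsilon$ is the cyclotomic character, and $\chi(\mathrm{Fr}_\ell)=\chi(\ell)$. We write $G_\Sigma$ for the Galois group of the maximal extension of $\mathbb Q$ unramified outside $\Sigma\cup\{\infty\}$, and $m$ for the product of the odd primes of $\Sigma$.

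Let $\Gamma=\mathbb Z_2^\times/\pm1$, with generator $\gamma=1+X$ and tautological character $\Psi:G_\Sigma\to\Gamma$. Put $\Lambda=\mathcal O[[\Gamma]]$ and $\Omega=\mathbb F[[\Gamma]]$, and let $\operatorname{ord}$ be the $X$-adic order. We have $\mathcal G_\Sigma=\Gamma\times\Delta$ with $\Delta$ finite.

Since $|\mathbb F|\ge4$, the group $\mathrm{SL}_2(\mathbb F)$ is perfect. By Tate's theorem [Ta], $N>1$.

### 2.1 Galois representations and Hecke algebras

For $h\in\mathcal N$, let $T_h$ be its Galois lattice, with determinant $\varepsilon$. At 2 it has an unramified quotient $T_h^-$ on which Frobenius acts by the unit root $\alpha_h\equiv\alpha$.

Let $\mathcal N_\Sigma\subset\mathcal N$ consist of the forms unramified outside $\Sigma$. Inertia at an odd prime acts through a pro-2 group, hence tamely. So for $h\in\mathcal N_\Sigma$ the eigenform $h_\Sigma=\sum_{(n,m)=1}a_n(h)q^n$ has level $m^2$.

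Let $\mathbf T_\Sigma$ be the full Hecke algebra of $S_2(\Gamma_0(m^2))$ over $W$, localized at the maximal ideal $\mathfrak m$ of $f_\Sigma$. On each space of oldforms, 0 is a simple root modulo $\varpi$ of the characteristic polynomial of $U_\ell$. Hence $\mathbf T_\Sigma$ is reduced, and its $\bar{\mathbb Q}_2$-points are the $h_\Sigma$.

By [Ca], $\mathbf T_\Sigma$ carries a deformation $T_\Sigma$ of $\bar\rho$. Since $\alpha\ne\alpha^{-1}$, an eigenline of a Frobenius element at 2 defines a free quotient $T_\Sigma^-$ interpolating the $T_h^-$.

As $m$ is odd and $\bar\rho|_{G_{\mathbb Q_2}}$ is not scalar, multiplicity one holds: $J_0(m^2)[\mathfrak m]\simeq\bar\rho$ [Bu, Proposition 2.4]. With Assumption 1.1(2), this gives
$$H_1(X_0(m^2),W)_{\mathfrak m}\simeq\mathbf T_\Sigma[\langle c\rangle].\tag{2.1}$$

### 2.2 Modular symbols

For $h\in\mathcal N$ and cusps $x,y$, put
$$\varphi_h^\pm\{x,y\}=\frac{2\pi i}{\Omega_h^\pm}\Big(\int_x^y\pm\int_{-x}^{-y}\Big)h(z)\,dz,\qquad\varphi_h^\pm(x)=\varphi_h^\pm\{\infty,x\}.$$
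The canonical periods $\Omega_h^\pm$ are chosen so that the values on closed cycles are algebraic and generate $\mathcal O$. Since $\bar\rho$ is not Eisenstein, all values are integral.

Define $\varphi_{h,\Sigma}^\pm$ from $h_\Sigma$ in the same way, with the same periods. It is integral because $m$ is odd. With $\tau$ the Gauss sum, put
$$L^{\rm alg}(h,\chi)=\tau(\chi^{-1})L(h\otimes\chi,1)/\Omega_h^{\chi(-1)},\qquad P_\ell(h,\chi)=L_\ell(h\otimes\chi,1)^{-1}.$$

## 3 The ETNC at the prime 2

Below, $h\in\mathcal N_\Sigma$, and $\chi$ has 2-power order and is unramified outside $\Sigma\cup\{\infty\}$.

### 3.1 Selmer complexes

Let $\mathcal T$ be a deformation of $\bar\rho$ over a complete noetherian local ring $R$, with a free $G_{\mathbb Q_2}$-quotient $\mathcal T^-$ lifting $\alpha$. Following [Ne], put
$$C_\Sigma(\mathcal T)=\operatorname{Cone}\big(\mathrm R\Gamma(G_\Sigma,\mathcal T)\to\mathrm R\Gamma(\mathbb Q_2,\mathcal T^-)\big)[-1].$$
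The module $\mathcal T$ is free over $R[\langle c\rangle]$. So the real place contributes no Tate cohomology, and perfectness, base change and duality hold as for odd $p$.

The complex $C_\Sigma(\bar\rho)$ has cohomology only in degrees 1 and 2, and has Euler characteristic zero. Hence $C_\Sigma(\mathcal T)$ is represented by a square matrix $R^a\to R^a$. Let $\mathcal D_\Sigma(\mathcal T)$ be its determinant, defined up to a unit. Tensoring with the Pontryagin dual $R^\vee$ shows that it generates the Fitting ideal of the dual of
$$\ker\big(H^1(G_\Sigma,\mathcal T\otimes R^\vee)\to H^1(\mathbb Q_2,\mathcal T^-\otimes R^\vee)\big).$$
For $q\notin\Sigma$, the localization triangle gives
$$\mathcal D_{\Sigma\cup\{q\}}(\mathcal T)\sim\det(1-q^{-1}\mathrm{Fr}_q\mid\mathcal T)\,\mathcal D_\Sigma(\mathcal T).\tag{3.1}$$

We write $\mathcal D_\Sigma$ for the determinant attached to the twist of $T_\Sigma$ by the tautological character of $\mathcal G_\Sigma$. We write $\mathcal D_\Sigma(h,\chi)\in\Lambda$ for the one attached to $T_h\otimes\chi\Psi$. Every $\mathcal D_\Sigma(h,\chi)$ reduces modulo $\varpi$ to
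$$\bar{\mathcal D}_\Sigma=\mathcal D_\Sigma(\bar\rho\otimes\Psi)\in\Omega.$$

Suppose $\chi^2=1$, and put $A=T_h\otimes\chi\otimes\mathbb Q_2/\mathbb Z_2$. Let $\mathrm{Sel}(h,\chi)\subset H^1(\mathbb Q,A)$ consist of the classes which vanish at every odd prime and in $H^1(\mathbb Q_2,A^-)$. As $\alpha\neq1$, this is the usual Selmer group. Let $\mathrm{tam}_\ell(h,\chi)$ be the length of the Frobenius invariants of $A^{I_\ell}/(A^{I_\ell})_{\rm div}$. Then
$$\operatorname{length}H^0(\mathbb Q_\ell,A)=\operatorname{length}\mathcal O/P_\ell(h,\chi)+\mathrm{tam}_\ell(h,\chi).$$

By Poitou–Tate duality, the dual of $H^2(C_\Sigma(T_h\otimes\chi))$ is an extension of $\mathrm{Sel}(h,\chi)$ by $\bigoplus_{\ell\mid m}H^0(\mathbb Q_\ell,A)$. Therefore, allowing infinite lengths,
$$\operatorname{length}\mathcal O/\mathcal D_\Sigma(h,\chi)(0)=\operatorname{length}\mathrm{Sel}(h,\chi)+\sum_{\ell\mid m}\big(\operatorname{length}\mathcal O/P_\ell(h,\chi)+\mathrm{tam}_\ell(h,\chi)\big).\tag{3.2}$$

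### 3.2 The 2-adic $L$-functions

As in [MTT], the symbol $\varphi=\varphi^\pm_{h,\Sigma}$ defines a measure on $(\mathbb Z/m)^\times\times\mathbb Z_2^\times$:
$$\mu^\pm(a\bmod2^nm)=\alpha_h^{-n}\varphi\Big(\frac a{2^nm}\Big)-\alpha_h^{-n-1}\varphi\Big(\frac a{2^{n-1}m}\Big)\qquad(n\ge1).$$
With $[x]$ the image of $x$ in $\Gamma$, put
$$\mathcal L_\Sigma(h,\chi)=\int_{x\equiv1\bmod4}\chi(x)^{-1}[x]^{-1}\,d\mu^{\chi(-1)}(x)\in\Lambda.$$
This is half of the integral over the whole group.

Since $U_\ell h_\Sigma=0$, omitting a prime $\ell$ from the modulus changes the projected measure only by a sign and a translation. The interpolation factor at 2 is a unit because $\alpha\ne1$. Hence
$$\mathcal L_\Sigma(h,\chi)(0)\sim L^{\rm alg}(h,\chi)\prod_{\ell\mid m}P_\ell(h,\chi).\tag{3.3}$$
Adding a prime to $\Sigma$ multiplies $\mathcal L_\Sigma(h,\chi)$ by the factor in (3.1), up to a unit.

By (2.1), the $c$-coinvariants of the homology are free of rank one. A basis gives a modular symbol with values in $\mathbf T_\Sigma$. The same construction then gives $\mathcal L_\Sigma\in\mathbf T_\Sigma[[\mathcal G_\Sigma]]$.

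### 3.3 Kato's divisibility

Kato's theorem [Ka, Theorem 17.4 (1), (2)] holds for every prime $p$ and every newform with good ordinary reduction at $p$. It says that the dual Selmer group over $\mathbb Q(\mu_{p^\infty})$ is torsion, and that its characteristic ideal divides the $p$-adic $L$-function after inverting $p$.

Apply it to the twist of $h$ by the odd-conductor part of $\chi$. Relaxing the condition at $\ell\mid m$ multiplies the characteristic ideal by at most the Euler factor; compare [GV, §2]. We obtain
$$\mathcal D_\Sigma(h,\chi)\ \text{ divides }\ \mathcal L_\Sigma(h,\chi)\ \text{ in }\Lambda[1/2].\tag{3.4}$$
This is our only use of Euler systems.

## 4 Proofs of the main results

### 4.1 The analytic $\mu$-invariant

**Proposition 4.1.** *The reduction $\bar{\mathcal L}_\Sigma$ of $\mathcal L_\Sigma(h,\chi)$ modulo $\varpi$ is non-zero. Up to a scalar it is independent of $h$ and $\chi$. For $\chi$ a character of $\Delta$, the specialization of $\mathcal L_\Sigma$ at $(h,\chi)$ is $\mathcal L_\Sigma(h,\chi)$ up to a unit.*

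*Proof.* Let $N_h$ be the level of $h$, and $\varphi$ the reduction of $\varphi_h^\pm$. It satisfies $\varphi(-x)=\varphi(x)$. Suppose that the measure on $\mathbb Z_2^\times$ attached to $\varphi$ vanishes on $1+4\mathbb Z_2$. Then it vanishes everywhere, so
$$\varphi(x)=\alpha^{-1}\varphi(2x)\qquad(x\in\mathbb Z[1/2]\setminus\mathbb Z).$$
The Hecke relation at 2 reads $\alpha\varphi(0)=\varphi(1/2)$. As $\alpha^2\ne1$, we get $\varphi(0)=0$. Hence $\varphi$ vanishes on $\mathbb Z[1/2]$.

Let $g\in\mathrm{SL}_2(\mathbb Z[1/2])$ have lower left entry divisible by $N_h$. It is the product of an element of $\Gamma_0(N_h)$ and an upper triangular matrix, so $\varphi\{g\infty,g0\}=0$. Thus $g\mapsto\varphi\{\infty,g\infty\}$ is invariant on the right under
$$\begin{pmatrix}1&\mathbb Z[1/2]\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\N_h\mathbb Z[1/2]&1\end{pmatrix}.$$
By Vaserstein's theorem [Va, Li], these two groups generate the group of all matrices which are upper unipotent modulo $N_h$.

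So the non-zero homomorphism on $\Gamma_0(N_h)$ defined by $\varphi$ is trivial on $\Gamma_1(N_h)$. On such a homomorphism $T_\ell$ acts by $1+\ell$, which contradicts Assumption 1.1(1). The measure is therefore non-zero on $1+4\mathbb Z_2$.

Since $\chi\equiv1$, the reduction of $\mathcal L_\Sigma(h,\chi)$ is the transform of this measure, multiplied by a unit and by Euler factors. Each Euler factor is a polynomial with constant term 1 in the transcendental element $[\ell]$. So the reduction is non-zero.

In particular $\varphi_{h,\Sigma}^\pm$ has non-zero reduction. This reduction is fixed by $c$ and killed by $\mathfrak m$, so by (2.1) it is unique up to a scalar. The remaining assertions follow. ∎

### 4.2 The algebraic $\mu$-invariant

**Proposition 4.2.** $\bar{\mathcal D}_\Sigma\neq0$.

*Proof.* Put $V=\bar\rho\otimes\Psi$, a module over $\Omega$. Suppose that the free module $H^1(C_\Sigma(V))\subset H^1(G_\Sigma,V)$ has rank $e>0$. The groups $H^1(\mathbb Q_\ell,V)$ are torsion for odd $\ell$. So we can choose cocycles $x_1,\dots,x_e$ representing independent classes of $H^1(C_\Sigma(V))$ which vanish at every $\ell\mid m$.

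The involution $\iota:\gamma\mapsto\gamma^{-1}$ carries $V$ to its dual $\bar\rho\otimes\Psi^{-1}$. Put $y_j=\iota x_j$. After fixing local trivializations, global duality attaches to $y_j$ a linear form
$$\lambda_j:H^2(C_\Sigma(V))\to\Omega.$$

*A height formula.* The class $x_i\cup y_j\in H^2(G_\Sigma,\Omega)$ vanishes at every place. By the Hasse principle for the Brauer group, $x_i\cup y_j=d\kappa_{ij}$ for a continuous cochain $\kappa_{ij}$. For $\sigma\in G_\Sigma$ with $\operatorname{tr}\bar\rho(\sigma)\ne0$, the operator $\sigma-1$ is invertible, and we put
$$H_{ij}(\sigma)=\kappa_{ij}(\sigma)+\big\langle x_i(\sigma),\sigma(\sigma-1)^{-1}y_j(\sigma)\big\rangle.$$
This is the value at $\sigma$ of the difference of two trivializations of $x_i\cup y_j$ on $\overline{\langle\sigma\rangle}$. That difference is a homomorphism.

Let $q\notin\Sigma$ be a prime with $\operatorname{tr}\bar\rho(\mathrm{Fr}_q)\neq0$. Assume that the quadratic character $\xi_q:G_{\mathbb Q}\to\mathbb F_2$ of conductor $q$ is trivial at $\Sigma\cup\{\infty\}$. Then $C_{\Sigma\cup\{q\}}(V)\simeq C_\Sigma(V)$, and cup product with $\xi_q$ gives a map $\beta_q:H^1\to H^2$. We claim that
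$$\lambda_j(\beta_qx_i)=H_{ij}(\mathrm{Fr}_q).\tag{4.1}$$

This is the usual decomposition of a height into local terms [Ne, Chapter 11]. The left side is the pairing of $\xi_q$ with the compactly supported class $x_i\cup y_j$. It equals $\sum_w\operatorname{inv}_w(\xi_q\cup z_w)$, where $z_w$ is the difference between $\kappa_{ij}$ and the local trivialization at $w$. Only $w=q$ contributes. There $z_q$ is unramified, and the term is $z_q(\mathrm{Fr}_q)$. This proves (4.1).

*Choice of $q$.* Let $G'$ be the kernel of the action on $V$. Then $G_\Sigma/G'=\mathrm{SL}_2(\mathbb F)\times\Gamma$, and the closed additive span of this group in $\operatorname{End}V$ is $M_2(\Omega)$. So the image of $(x_i):G'\to V^e$ is an $M_2(\Omega)$-submodule. It has full rank, because $H^1(G_\Sigma/G',V)$ is killed by $X$. It therefore contains $X^bV^e$ for all large $b$.

Let $e_1,e_2$ be a symplectic basis of $\bar\rho$. Choose $\tau_i,\tau_i'\in G'$ with
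$$x_j(\tau_i)=\delta_{ij}\gamma X^be_1,\qquad x_j(\tau'_i)=\delta_{ij}X^be_2.$$
Choose $\sigma_0$ generating a pro-odd subgroup, with $\bar\rho(\sigma_0)\neq1$. Then $H(\sigma_0)=0$. On $G'$ we have
$$\kappa_{ij}([\tau,\tau'])=\langle x_i(\tau),y_j(\tau')\rangle+\langle x_i(\tau'),y_j(\tau)\rangle.$$
Hence $\sigma=\sigma_0\prod_i[\tau_i,\tau_i']$ satisfies
$$H(\sigma)=(\gamma+\gamma^{-1})X^b\iota(X)^b\cdot\mathrm{Id}.$$

This $\sigma$ acts trivially on every abelian 2-extension of $\mathbb Q$. Given $n$, Chebotarev's theorem therefore provides $q\equiv1\bmod2^{n+3}$ satisfying the conditions for (4.1), with $\operatorname{ord}\det H(\mathrm{Fr}_q)=e(2b+2)$.

The $x_i$ and $\lambda_j$ do not depend on $q$. So the determinant of $\beta_q:H^1\to H^2/\text{torsion}$ is non-zero, and has order at least $e(2b+2)$ minus a constant. Take $b$ so large that this order exceeds $\operatorname{ord}\bar{\mathcal L}_\Sigma$.

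*The contradiction.* Let $G$ be the quotient of order $2^n$ of $(\mathbb Z/q)^\times$, with generator $1+S$. Let $\mathcal D\in\Lambda[G]$ be the determinant, for $\Sigma\cup\{q\}$, of the tautological twist of $T_f\otimes\Psi$.

Modulo $\varpi$ its matrix is $M_0+SM_1+\cdots$, and $M_1$ induces $\beta_q$ from the kernel to the cokernel of $M_0$. Putting $M_0$ in Smith form gives
$$\mathcal D\equiv S^ed\pmod{(\varpi,S^{e+1})},$$
where $d\in\Omega$ is a non-zero multiple of $\det\beta_q$.

Let $\psi$ be a faithful character of $G$. We may have chosen $n$ so large that $e\,v(\psi(S))<v(\varpi)$. Then $\psi(S)^{-e}\mathcal D_{\Sigma\cup\{q\}}(f,\psi)$ is integral with reduction $d$, so it has $\lambda$-invariant $\operatorname{ord}d$.

The Euler factor at $q$ is a unit. So by Proposition 4.1, $\mathcal L_{\Sigma\cup\{q\}}(f,\psi)$ has $\lambda$-invariant $\operatorname{ord}\bar{\mathcal L}_\Sigma<\operatorname{ord}d$. This contradicts (3.4). ∎

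**Corollary 4.3.** *We have $\mathcal L_\Sigma(h,\chi)=\theta(h,\chi)\mathcal D_\Sigma(h,\chi)$ with $\theta(h,\chi)\in\Lambda$. If $\theta(h,\chi)$ is a unit for one triple $(\Sigma,h,\chi)$, it is a unit for all.*

*Proof.* Integrality follows from (3.4) and Proposition 4.2. The reduction of $\theta(h,\chi)$ has order $\operatorname{ord}\bar{\mathcal L}_\Sigma-\operatorname{ord}\bar{\mathcal D}_\Sigma$. This is independent of $(h,\chi)$, and by (3.1) it does not change when $\Sigma$ grows. ∎

### 4.3 A rigid lift

Let $\mathfrak v=\mathfrak{sl}_2(\mathbb F)/\mathbb F\cdot\mathrm{Id}$. In the basis $E_{12},E_{21}$, a matrix of $\mathrm{SL}_2(\mathbb F)$ acts on $\mathfrak v$ by the squares of its entries. Thus $\mathfrak v$ is the Frobenius twist of $\bar\rho$.

The cocycle $g\mapsto gE_{11}g^{-1}-E_{11}$ takes values in $\mathfrak{sl}_2$. Let $\delta$ be its class in $H^1(\mathrm{SL}_2(\mathbb F),\mathfrak v)$. As the group is perfect, $\mathfrak{gl}_2/\mathbb F$ has no invariants, so $\delta\ne0$. This cohomology group has dimension one [Al], so $\delta$ spans it.

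Call a prime $q\nmid2N$ *admissible* if $\bar\rho(\mathrm{Fr}_q)$ has order 2. Let $Q$ be a product of distinct admissible primes. For $w\mid2NQ$, let $\mathfrak n_w\subset\mathfrak v$ be the line corresponding to the stable line of $\bar\rho|_{G_{\mathbb Q_w}}$. At 2 we take the stable line with quotient $\alpha$.

Let $S_Q\subset H^1(\mathbb Q,\mathfrak v)$ consist of the classes which are unramified outside $2NQ$ and come from $H^1(\mathbb Q_w,\mathfrak n_w)$ at each $w\mid2NQ$.

**Lemma 4.4.** *There is a $Q$ with $S_Q\subset\mathbb F\delta$.*

*Proof.* Suppose $x\in S_Q\setminus\mathbb F\delta$. Its restriction to $\ker\bar\rho$ is non-zero, so its values there span $\mathfrak v$. By Chebotarev's theorem there is an admissible $q\nmid Q$ at which $x$ spans the line $H^1_{\rm ur}(\mathbb Q_q,\mathfrak v)=\mathfrak v/\mathfrak n_q$.

Let $y\in S_{Qq}$. The local conditions away from $q$ are isotropic, and $H^1(\mathbb R,\mathfrak v)=0$. By reciprocity, $y$ is orthogonal to $x$ at $q$, hence unramified at $q$. An unramified class coming from $\mathfrak n_q$ is zero. So $S_{Qq}$ is a subspace of $S_Q$ not containing $x$. Repeat. ∎

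Fix such a $Q$. Put $M=NQ$, and let $r$ be the number of primes dividing $M$. Define signs $\nu_\ell$ for $\ell\mid M$ as follows.

- If $r$ is odd, put $\nu_\ell=1$ for all $\ell$.
- If $r$ is even, fix $\ell_0\mid N$, and put $\nu_{\ell_0}=-1$ and $\nu_\ell=1$ for $\ell\ne\ell_0$.

A deformation of $\bar\rho$ is *of type* $(M,\nu)$ if it has determinant $\varepsilon$, is unramified outside $2M$, and satisfies two local conditions.

- At 2, it has a free unramified quotient of rank one lifting $\alpha$.
- At $\ell\mid M$, it has a free unramified quotient of rank one on which Frobenius acts by $\nu_\ell$.

These quotients are unique, because the residual local representations are not scalar.

**Proposition 4.5.** *The universal deformation ring of type $(M,\nu)$ is $W$. The universal deformation is $T_g$ for a newform $g\in\mathcal N$ of level $M$, with $a_\ell(g)=\nu_\ell$ for $\ell\mid M$.*

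*Proof.* Let $(1+\epsilon z)\bar\rho$ be a first-order deformation of this type, where $z$ is a cocycle with values in $\mathfrak{sl}_2$. Its image in $H^1(\mathbb Q,\mathfrak v)$ lies in $S_Q\subset\mathbb F\delta$. After conjugating by an element of $1+\epsilon\,\mathfrak{gl}_2$, we may assume $z=\xi\cdot\mathrm{Id}$ for a homomorphism $\xi:G_{\mathbb Q}\to\mathbb F$.

The condition at 2 says that $\xi$ is unramified there. At $\ell\mid M$, write $\bar\rho=\left(\begin{smallmatrix}1&b_\ell\\0&1\end{smallmatrix}\right)$. The condition says that some row vector $(\epsilon y,1)$ is invariant, that is, $\xi=yb_\ell$. In particular $\xi$ is unramified at the primes dividing $Q$. So $\xi=0$ by Assumption 1.1(4).

Thus the tangent space is zero, and the corresponding Selmer group in $H^1(\mathbb Q,\mathfrak{sl}_2)$ has dimension at most one.

The framed local conditions are smooth, of the following relative dimensions $d_w$.

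- At $\ell\mid M$, one chooses a line and a cocycle with values in $\varepsilon$. Such cocycles lift because $H^2(\mathbb Q_\ell,\mathbb Z_2(1))$ is free. So $d_\ell=1+2=3$.
- At 2, one chooses a line, an unramified character and a cocycle. There is no obstruction since $\alpha^2\neq1$. So $d_2=1+1+2=4$.
- At infinity, one chooses a non-scalar matrix of trace 0 and determinant $-1$. So $d_\infty=2$.

By the Greenberg–Wiles formula, the dimension of the Selmer group minus that of the dual Selmer group is
$$\dim H^0(\mathbb Q,\mathfrak{sl}_2)-\dim H^0(\mathbb Q,\mathfrak{gl}_2/\mathbb F)+\sum_w(d_w-3)=1.$$
So the dual Selmer group vanishes. The problem is unobstructed, and its ring is $W$.

The lift to $W$ is Barsotti–Tate at 2, since $\alpha^2\neq1$. By Kisin's theorem [Ki, Theorem 0.1], a Barsotti–Tate 2-adic lift with determinant $\varepsilon$ of a modular non-solvable representation is modular. By the Ramanujan bound, the resulting form is ramified at each $\ell\mid M$. ∎

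From now on $\mathcal O=W$ for the form $g$. Let $t_\ell$ be the valuation of the off-diagonal entry of a generator of tame inertia at $\ell\mid M$ acting on $T_g$. It is zero for $\ell\mid N$.

The $g$-eigenspace $H_g$ of $H=H^1(X_0(M),W)$ has a basis $\omega_1,c\omega_1$, by Assumption 1.1(2). Let $\eta$ be the cup product of these two classes.

**Lemma 4.6.** *We have $v(\eta)\le r+\sum_{\ell\mid M}t_\ell$. Moreover $8\pi^2(g,g)\sim\eta\,\Omega_g^+\Omega_g^-$, where $(g,g)=\int_{X_0(M)}|g|^2dx\,dy$.*

*Proof.* Let $\mathbf T$ be the local factor attached to $g$ of the full Hecke algebra of level $M$ over $W$. It is reduced, since the $U_\ell$ are semisimple in weight 2 and squarefree level [CE]. It carries a deformation $\rho$ of $\bar\rho$.

For $\ell\mid M$, let $u_\ell$ be the unramified character sending Frobenius to $U_\ell$. Choose $\sigma\in G_{\mathbb Q_\ell}$ with $\bar\rho(\sigma)\neq1$. The matrix $\rho(\sigma)-u_\ell(\sigma)$ has determinant zero and a unit entry, so its image is a free direct summand of rank one. Checking on each eigenform gives
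$$\rho|_{G_{\mathbb Q_\ell}}\simeq\begin{pmatrix}\varepsilon u_\ell^{-1}&*\\0&u_\ell\end{pmatrix},\qquad(U_\ell^2-1)\,n_\ell=0,$$
where $n_\ell$ is the value of $*$ on a generator of tame inertia.

Over $\mathbf T/(U_\ell-\nu_\ell)_{\ell\mid M}$ the deformation has type $(M,\nu)$, so this quotient is $W$. The ideal of $g$ is therefore generated by the $U_\ell-\nu_\ell$. It is killed by
$$t=\prod_{\ell\mid M}(U_\ell+\nu_\ell)\,n_\ell.$$
So $t$ acts on $H$ as $t(g)$ times the orthogonal projection onto $H_g[1/2]$. Since $H$ is unimodular, the image of this projection is the dual lattice $\eta^{-1}H_g$. Hence $v(\eta)\le v(t(g))=r+\sum t_\ell$.

For the second assertion, the classes of $2\pi i\,g\,dz$ and of its conjugate are $\frac12(\Omega_g^+\varphi_g^+\pm\Omega_g^-\varphi_g^-)$. Their cup product is $\pm8\pi^2i\,(g,g)$. Since $\varphi_g^\pm\sim\omega_1\pm c\omega_1$, we have $\varphi_g^+\cup\varphi_g^-\sim2\eta$. ∎

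### 4.4 An odd toric period

Let $B$ be the definite quaternion algebra ramified at the primes $\ell\mid M$ with $\nu_\ell=1$; their number is odd. Let $R$ be an Eichler order of discriminant $M$, and $U$ the normalizer of $\hat R$ in $\hat B^\times$. Then $[U:\hat{\mathbb Q}^\times\hat R^\times]=2^r$.

Put $Y=B^\times\backslash\hat B^\times/U$. For $x\in Y$, put $R_x=B\cap x\hat Rx^{-1}$ and $\Gamma_x=(B^\times\cap xUx^{-1})/\mathbb Q^\times$. For functions on $Y$, put
$$\langle\phi,\phi'\rangle=\sum_{x\in Y}\frac{\phi(x)\phi'(x)}{|\Gamma_x|}.$$

For $n$ prime to $M$, let $U(n)$ be the double coset of the primitive elements of $\hat R$ of norm $n$. It is stable under inversion. The corresponding operator is self-adjoint, and its kernel for this pairing is
$$K_n(x,y)=\big|(B^\times\cap xU(n)y^{-1})/\mathbb Q^\times\big|.$$
These operators span the Hecke algebra away from $M$.

Localize the module of $W$-valued functions on $Y$ at the maximal ideal of $g$. By Jacquet–Langlands, its eigenforms correspond with multiplicity one to the newforms of $\mathcal N$ of level $M$ with signs $\nu_\ell$. Here we use that $\bar\rho$ is ramified at $\ell_0$, and that the normalizer at $\ell_0$ acts by $-a_{\ell_0}$. By Proposition 4.5 the only such form is $g$. So the localization is $W\phi$, for a function $\phi$ which is non-zero modulo 2.

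**Lemma 4.7.** *For every $x\in Y$, $\phi(x)/|\Gamma_x|$ lies in $W$.*

*Proof.* The involutions of $\Gamma_x$ generate finitely many imaginary quadratic fields. Since $\mathrm{SL}_2(\mathbb F)$ is perfect, there is a prime $n\nmid2M$ which is inert in all of them and for which $a_n(g)$ is a unit.

No involution of $\Gamma_x$ has a fixed point on $U(n)/U=\mathbb P^1(\mathbb F_n)$. So a Sylow 2-subgroup of $\Gamma_x$ acts freely on this set. Its order therefore divides $\sum_{k\in U(n)/U}\phi(xk)=a_n(g)\phi(x)$. ∎

For an imaginary quadratic order $\mathfrak o$, let $\iota_{\mathfrak o}(x)$ be the number of quadratic subfields $K\subset B$ with $K\cap R_x\simeq\mathfrak o$.

**Proposition 4.8.** *The number $\langle\phi,\phi\rangle$ is a unit. There is an order $\mathfrak o$, of conductor prime to $M$, such that $\langle\phi,\iota_{\mathfrak o}\rangle$ is a unit.*

*Proof.* The projector onto $W\phi$ is an idempotent of the Hecke algebra. So there are finitely many $c_n\in W$ with
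$$\frac{\phi(x)\phi(y)}{\langle\phi,\phi\rangle}=\sum_nc_nK_n(x,y).\tag{4.2}$$
This shows that $\langle\phi,\phi\rangle^{-1}\in W$. By Lemma 4.7, $\langle\phi,\phi\rangle\in W$. So it is a unit.

Inversion acts on the set counted by $K_n(x,x)$. Hence $K_n(x,x)$ is congruent modulo 2 to the number of elements of that set whose square is 1 in $B^\times/\mathbb Q^\times$.

Non-trivial involutions of $B^\times/\mathbb Q^\times$ correspond bijectively to quadratic subfields $K\subset B$. The involution attached to $K$ is represented by a generator $j$ of the trace zero elements of $K\cap R_x$, which is primitive in $R_x$. It lies in $xU(n)x^{-1}$ exactly when the norm of $j$ is $n$ times a divisor of $M$. This condition depends only on the order $K\cap R_x$, and it forces the conductor of that order to be prime to $M$.

So modulo 2, each function $K_n(x,x)$ is a constant plus a finite sum of functions $\iota_{\mathfrak o}$.

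Now set $y=x$ in (4.2), and apply the inverse of the Frobenius automorphism of $W$. Modulo 2 this sends $\phi(x)^2$ to $\phi(x)$, and it fixes the integers $\iota_{\mathfrak o}(x)$. We get
$$\phi\equiv c_0'+\sum_{\mathfrak o}c'_{\mathfrak o}\,\iota_{\mathfrak o}\pmod2$$
with coefficients in $W$. By Lemma 4.7, pairing with $\phi$ preserves this congruence. Since $\langle\phi,1\rangle=0$ and $\langle\phi,\phi\rangle$ is a unit, some $\langle\phi,\iota_{\mathfrak o}\rangle$ is a unit. ∎

### 4.5 An upper bound for two special values

Let $K$ be the fraction field of the order $\mathfrak o$ of Proposition 4.8. Let $D$ be its discriminant, $\chi_K$ its character, and $s$ the number of primes dividing $(M,D)$.

**Proposition 4.9.** $v\big(L^{\rm alg}(g,1)\,L^{\rm alg}(g,\chi_K)\big)\le s+2+\sum_{\ell\mid M}t_\ell$.

*Proof.* Let $Y'=B^\times\backslash\hat B^\times/\hat R^\times$, with weights $w_x=|R_x^\times/\pm1|$. The weighted sum over $Y'$ of a function on $Y$ is $2^r$ times its weighted sum over $Y$.

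By Eichler's theory, the conjugacy classes of optimal embeddings of $\mathfrak o$ in the orders $R_x$, for $x\in Y'$, form $2^{r-s}$ torsors under $\operatorname{Pic}\mathfrak o$. The group $U$ permutes these torsors transitively. Let $P_{\mathfrak o}$ be the sum of $\phi$ over one of them, divided by $|\mathfrak o^\times/\pm1|$. Each subfield gives two embeddings, so
$$\langle\phi,\iota_{\mathfrak o}\rangle=2^{-r}\cdot\tfrac12\cdot2^{r-s}P_{\mathfrak o}.$$
Hence $v(P_{\mathfrak o})=s+1$. The Hecke relations between CM points of different conductors show that $P_{\mathfrak o}$ is an integral multiple of $P=P_{\mathcal O_K}$. So $v(P)\le s+1$.

We use Gross's formula [Gr] in the form given in [CST, Theorem 1.2]. Its hypotheses hold: $M$ is squarefree, $\mathcal O_K$ embeds optimally in some $R_x$, and a prime of $M$ ramified in $K$ is ramified in $B$ exactly when $a_\ell(g)=1$. The formula is
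$$L(g,1)\,L(g\otimes\chi_K,1)=2^{-s}\,\frac{8\pi^2(g,g)}{\sqrt{|D|}}\cdot\frac{P^2}{\sum_{x\in Y'}\phi(x)^2/w_x}.$$
The last denominator is $2^r\langle\phi,\phi\rangle$, of valuation $r$. By Lemma 4.6, the valuation to be estimated is
$$-s+v(\eta)+2v(P)-r\le s+2+\sum_{\ell\mid M}t_\ell.\qquad∎$$

### 4.6 A lower bound for two Selmer groups

**Proposition 4.10.** *If $\chi^2=1$, then $\mathrm{Sel}(g,\chi)\neq0$. Moreover $\mathrm{tam}_\ell(g,1)\ge t_\ell$ for $\ell\mid M$, and $\mathrm{tam}_\ell(g,\chi_K)\ge1$ for $\ell\mid(M,D)$.*

*Proof.* Untwisting $\delta$ by Frobenius gives a non-zero class $\delta'\in H^1(\mathbb Q,\bar\rho)$. This group injects in $H^1(\mathbb Q,A)$, where $A=T_g\otimes\chi\otimes\mathbb Q_2/\mathbb Z_2$. We check the local conditions.

At 2, the cocycle defining $\delta$ takes values in $\mathfrak n_2$ on upper triangular matrices. So $\delta'$ vanishes in $H^1(\mathbb Q_2,A^-)$.

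At $\ell\nmid2N$, the decomposition group has cyclic image. Either this image has odd order, or it has order 2 and $\bar\rho$ is free over it. In both cases $\delta'$ restricts to zero.

At $\ell\mid N$, the class $\delta'$ is the image of $b_\ell^{1/2}\in H^1(\mathbb Q_\ell,\mathbb F)$, where $\mathbb F$ is the stable line. The stable line of $A$ is
$$A^+=W\otimes(\mathbb Q_2/\mathbb Z_2)(\varepsilon\nu),\qquad\nu^2=1.$$
The group $H^0(\mathbb Q_\ell,A^+)$ is finite, cyclic and non-zero. So the map
$$H^1(\mathbb Q_\ell,\mathbb F)\to H^1(\mathbb Q_\ell,A^+)[2]$$
has one-dimensional target. It is defined over $\mathbb F_2$, so the image of $b_\ell^{1/2}$ is a multiple of the image of $b_\ell$. But $b_\ell$ is the extension class of $\bar\rho$, and so dies in $H^1(\mathbb Q_\ell,\bar\rho)$. Hence $\delta'$ vanishes in $H^1(\mathbb Q_\ell,A)$. This proves that $\delta'\in\mathrm{Sel}(g,\chi)$.

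For $\chi=1$ and $\ell\mid Q$, the module $A^{I_\ell}/(A^{I_\ell})_{\rm div}$ is $W/2^{t_\ell}$, and Frobenius acts on it by $\nu_\ell=1$. For $\ell\mid N$ we have $t_\ell=0$.

Finally, let $\chi=\chi_K$ and $\ell\mid(M,D)$. Then $A^{I_\ell}$ is finite and contains $H^0(\mathbb Q_\ell,\bar\rho)\neq0$. ∎

### 4.7 Proof of Theorem 1.2 and of its corollaries

Take $\Sigma$ containing the primes dividing $MD$. Add the formulas (3.2) for $(g,1)$ and $(g,\chi_K)$, and subtract the sum from the corresponding sum of the valuations in (3.3). The Euler factors cancel. By Propositions 4.9 and 4.10,
$$v\big(\theta(g,1)(0)\big)+v\big(\theta(g,\chi_K)(0)\big)\le\Big(s+2+\sum t_\ell\Big)-\Big(2+\sum t_\ell+s\Big)=0.$$
Both terms on the left are non-negative, so $\theta(g,1)$ is a unit.

By Corollary 4.3, every $\theta(h,\chi)$ is a unit, for every $\Sigma$. Together with Propositions 4.1 and 4.2, this proves Corollary 1.3. Evaluating at $X=0$ and comparing (3.2) with (3.3) proves Corollary 1.4.

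It remains to pass to the Hecke algebra. Write $\mathbf T_\Sigma[[\mathcal G_\Sigma]]=\mathbf T_\Sigma[\Delta][[X]]$. The ring $\mathbf T_\Sigma[\Delta]$ is local, reduced, and finite flat over $W$.

By Propositions 4.1 and 4.2, neither $\mathcal L_\Sigma$ nor $\mathcal D_\Sigma$ vanishes modulo its maximal ideal. By Weierstrass preparation, each is a unit times a distinguished polynomial. By Corollary 1.3, the two polynomials have the same image at every $\bar{\mathbb Q}_2$-point $(h,\chi)$ of $\mathbf T_\Sigma[\Delta]$. They are therefore equal. The statement on Fitting ideals was shown in section 3.1. ∎
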